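\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale=0.76]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\begin{document}

\title{Rayleigh's Speckle Law for Scattering of Beams\\ from Randomly Rough Periodic Surfaces\\ via the Floquet-Bloch Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A manufactured grating is rough in every period, and a beam reflected from it shows a speckle pattern between the diffraction orders. The statistical laws for this pattern are usually derived from small-roughness, Kirchhoff or independent-scatterer approximations. We prove them for the full Helmholtz equation above a sound-soft surface in two and three dimensions. The surface may be any smooth periodic profile plus a stationary Gaussian field of arbitrary variance and correlation length, and the wave number is arbitrary. For wide beams, the diffuse far field becomes a circular complex Gaussian process. Its variance is a continuous, reciprocal and strictly positive scattering coefficient, for which we give an exact formula. The power reflected into a fixed solid angle becomes deterministic, and the diffuse and diffracted powers add up to the incident power. We also prove that quasiperiodic supercell computations converge to these quantities. The main tool is a regularity theorem for arbitrary stationary surfaces: the Bloch components of the field have moments of all orders and depend H\"older continuously on the quasiperiodicity.
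\end{abstract}

\section{Introduction}

A periodic surface reflects a time-harmonic plane wave into finitely many directions, and the Floquet-Bloch transform carries this description over to beams~\cite{LN}. Lechleiter and Zhang~\cite{LZ} turned the transform into a convergent numerical scheme for sound-soft curves in the plane. Their analysis rests on a regularity theorem which makes the quasiperiodic solutions continuous in the quasiperiodicity. Biperiodic surfaces, local defects and schemes of higher order are treated in~\cite{L,Z}.

Real surfaces deviate from the periodic design everywhere. Optics and remote sensing describe the reflection of a wide beam from such a surface by three rules~\cite{BS,Go,Vo}. First, the reflected power splits into sharp diffraction orders and a diffuse part whose mean has a continuous density, the scattering coefficient. Second, the diffuse amplitude in a fixed direction is a circular complex Gaussian variable, so that the intensity is exponentially distributed. This is Rayleigh's law for speckle. Third, the power collected in a fixed solid angle does not depend on the sample.

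The usual derivations expand in the height of the roughness~\cite{Rice}, use the Kirchhoff approximation~\cite{BS}, or postulate that different parts of the surface scatter independently~\cite{Go}. None of this applies when height, correlation length and wavelength are comparable. Rigorous results on speckle are available for paraxial models of random media~\cite{BN,GS}. For rough surfaces, the rigorous theory of Chandler-Wilde and Monk~\cite{CM} and Chandler-Wilde and Elschner~\cite{CE} is deterministic. It requires bounded height, which excludes Gaussian surfaces, and in three dimensions it does not cover plane waves. Rathsfeld~\cite{Ra} discusses the resulting difficulties in defining far-field intensities and in simulating them with periodic gratings. We know of no earlier proof of the three rules for the Helmholtz equation with roughness of fixed size. This paper gives one.

Here is the result in its simplest form. Let $d\in\{1,2\}$ and consider the sound-soft surface $z=f_0(x)+Z(x)$, $x\in\R^d$. The profile $f_0$ is smooth and periodic with respect to a lattice $\Lambda$, and $Z$ is a centered Gaussian field with covariance $h_0^2\exp(-|x|^2/l_0^2)$ for arbitrary $h_0,l_0>0$. A beam of width $R$ and horizontal wave vector $\alpha$ hits the surface. Let $S_R(\xi)$ be the normalized far-field amplitude in the direction with horizontal wave vector $\xi$. Theorem~\ref{th:main} provides a continuous function $\sigma>0$ such that, as $R\to\infty$,
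\[
 \P\big(|S_R(\xi)|^2>t\,\sigma(\xi,\alpha)\big)\to e^{-t}
 \qquad\text{for } t\ge0,\ 2(\xi-\alpha)\notin\Lambda^*,
\]
and such that, weakly in probability,
\[
 |S_R(\xi)|^2\d\xi\ \to\ \sum_{j\in\Lambda^*}e_j(\alpha)\,\delta_{\alpha+j}+\sigma(\xi,\alpha)\d\xi .
\]
The limit is a deterministic probability measure. Theorem~\ref{th:cell} shows that $\sigma$ and the efficiencies $e_j$ can be computed from quasiperiodic problems on large cells.

By Hadamard's formula, the sensitivity of the far field to the surface is a product of two total fields. To control its variance in a given direction we therefore need fourth moments of plane-wave solutions, whereas energy estimates give only second moments. We obtain all moments by interpolating between two bounds. Deterministically, the part of the incident wave that arrives at distance about $r$ from a point contributes at most $r^\eps$ to the field there. Three dimensions are the borderline case for this bound. In mean square, stationarity improves $r^\eps$ to a negative power of $r$.

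Several other ingredients are borrowed. The weighted estimates follow the commutator method of~\cite{CE}. The ansatz of a plane wave times a stationary field is known in the engineering literature as the stochastic Floquet theorem~\cite{NOM}. The limit theorem uses Gaussian integration by parts as in~\cite{NP,NO}, and our formula for $\sigma$ is modeled on covariance formulas from stochastic homogenization~\cite{GM,MO}.

Section~\ref{se:scatter} sets up the scattering problem for surfaces of slowly growing height. Section~\ref{se:bloch} contains the Bloch decomposition and the regularity theorem. Section~\ref{se:fluct} studies the fluctuations of the far field, and Section~\ref{se:main} proves the main result. The supercell scheme is analyzed in Section~\ref{se:cell}, and Section~\ref{se:ex} treats slightly rough gratings as an example.

\textit{Notation:} Points are written $(x,z)\in\R^d\times\R$. The wave number $k>0$ is fixed, $K=\{\xi\in\R^d:|\xi|<k\}$, and $\beta(\xi)=\sqrt{k^2-|\xi|^2}$, with $\beta(\xi)=\i\sqrt{|\xi|^2-k^2}$ outside $K$. The lattice $\Lambda\subset\R^d$ has a closed fundamental parallelepiped $Y$ centered at $0$, and $\Lambda^*=\{j: j\cdot n\in2\pi\mathbb Z\text{ for all }n\in\Lambda\}$. We write $B_L=\{|x|<L\}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. We fix $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and set $\chi_L=\chi(\cdot/L)$. The norm $\|\cdot\|_p$ is that of $L^p(\P)$.

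\section{Aperiodic Incident Waves and Surfaces of Unbounded Height}\label{se:scatter}

For $a\in C_0^\infty(K)$ we consider the incident Herglotz wave
\[
 u^i[a](x,z)=\int_K a(\alpha)\,e^{\i\alpha\cdot x-\i\beta(\alpha)z}\d\alpha .
\]
Suppose first that $f\in C_b^4(\R^d)$ is real, and let $\Gamma=\{z=f(x)\}$ and $\Omega=\{z>f(x)\}$. The total field $u=u[a]$ solves $\Delta u+k^2u=0$ in $\Omega$, vanishes on $\Gamma$, and satisfies the radiation condition
\begin{equation}\label{eq:rc}
 (u-u^i[a])(x,z)=\int_{\R^d}b[a](\xi)\,e^{\i\xi\cdot x+\i\beta(\xi)z}\d\xi
 \qquad\text{for } z>\sup f.
\end{equation}
We call the restriction of $b[a]$ to $K$ the \emph{far field}. For compactly supported $f$, the function $\beta\,b[a]$ is a constant multiple of the classical far-field pattern.

Fix $h>0$, choose $M\ge\max\{\|f\|_{C^4},h+2\}$, and set $H=2M$. Let $\Omega_H=\Omega\cap\{z<H\}$, $\Gamma_H=\{z=H\}$ and $V=\{v\in H^1(\Omega_H):v|_\Gamma=0\}$. Let $T$ be the Fourier multiplier with symbol $\i\beta$. The variational formulation is to find $u\in V$ with
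\begin{equation}\label{eq:var}
 \langle Au,v\rangle:=\int_{\Omega_H}\big[\nabla u\cdot\nabla\bar v-k^2u\bar v\big]-\int_{\Gamma_H}Tu\,\bar v
 =\int_{\Gamma_H}\Phi\,\bar v\qquad\text{for all }v\in V,
\end{equation}
where $\Phi(x)=-2\i\int\beta(\alpha) e^{-\i\beta(\alpha) H}a(\alpha)e^{\i\alpha\cdot x}\d\alpha$. The resulting total field does not depend on $H$. We use two known results.

\begin{theorem}\label{th:known}
(a) {\rm\cite[Th.~4.1]{CM}} The operator $A:V\to V^*$ is invertible, and $\|A^{-1}\|\le C(1+H-\inf f)^3$ with $C$ depending only on $k$.\\[1mm]
(b) {\rm\cite[Th.~3.1]{CE}} Let $|\rho|<1$, $ks\ge1$ and $m(x)=(s^2+|x|^2)^{\rho/2}$. Then $T-mTm^{-1}$ is bounded on $L^2(\R^d)$ with norm at most $C(\rho,k)\,s^{-1/2}$.
\end{theorem}

We need to know that all constants grow polynomially in $M$. In this section, $\lesssim$ denotes an inequality up to a factor $CM^C$, where $C$ depends only on $k$, $\Lambda$, $h$ and the exponents involved. With $\nu$ the upward unit normal and $J=(1+|\nabla f|^2)^{1/2}$, define the flattened field and the surface current by
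\[
 U[a](x,t)=u[a](x,f(x)+t),\qquad
 \phi[a](x)=\partial_\nu u[a](x,f(x))=J(x)\,\partial_tU[a](x,0).
\]
For $n\in\Lambda$ let $X_n=C^1((n+Y)\times[0,h])$, and put $\tn{U}^2=\sum_n\|U\|_{X_n}^2$. The function $U$ solves a divergence-form equation whose ellipticity constants and $C^3$ coefficient bounds are polynomial in $M$. Difference quotients give local $H^4$ estimates up to $t=0$ with polynomial constants. Hence
\begin{equation}\label{eq:reg}
 \|U\|_{X_n}\lesssim\|u\|_{H^1(\Omega_H\cap\{\operatorname{dist}(x,\,n+Y)<1\})}
\end{equation}
for every $u$ that solves the Helmholtz equation in the set on the right and vanishes on $\Gamma$.

\begin{definition}
A \emph{beam of width} $r\ge1$ with center $\alpha$ is a density $a=r^d\psi(r(\cdot-\alpha))$, where $\psi\in C_0^\infty(B_1)$, $\|\psi\|_{C^3}\le1$ and $k-|\alpha|\ge2/r$.
\end{definition}

A partition of unity writes every $a\in C_0^\infty(K)$ as a finite linear combination of beams.

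\begin{lemma}\label{le:det}
Let $a$ be a beam of width $r$.\\[1mm]
(a) For $0<\eps<1$ we have $\|U[a]\|_{X_0}\lesssim r^\eps$.\\[1mm]
(b) If $\int a=0$ and $\ell=r^{4/5}$, then $\big(\ell^{-d}\sum_{|n|\le\ell}\|U[a]\|_{X_n}^2\big)^{1/2}\lesssim r^{-1/5}$.\\[1mm]
(c) Let $f'$ be a second profile with $\|f'\|_{C^4}\le M$ and $f'=f$ on $B_L$, $L\ge1$. Then the corresponding solutions satisfy
\[
 \tn{U-U'}+\|\phi-\phi'\|_{L^2(\R^d)}+\|b-b'\|_{L^2(K)}\lesssim r^{3/2}L^{-1/2}.
\]
\end{lemma}

\begin{proof}
We begin with three estimates. For the weight $m$ of Theorem~\ref{th:known}(b) we have $|\nabla m|/m\le1/s$. Hence, for large $s$, the operator $A_m=mAm^{-1}$ extends from compactly supported functions to $V$, with $\|A_m-A\|\le Cs^{-1/2}$. Taking $s=CM^6$ gives $\|A_m^{-1}\|\le CM^3$. If $\rho\le0$, then $A_m(mu)=m\Phi$. If $\rho>0$, then $m^{-1}A_m^{-1}(m\Phi)$ lies in $V$ and solves~\eqref{eq:var}, so it equals $u$. In both cases
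\begin{equation}\label{eq:weight}
 \|\langle x\rangle^\rho u\|_{H^1(\Omega_H)}\lesssim\|\langle x\rangle^\rho\Phi\|_{L^2},\qquad|\rho|<1.
\end{equation}
Next, $|\beta(\xi)-\beta(\xi')|\le C(|\xi-\xi'|^{1/2}+|\xi-\xi'|)$. Young's inequality on the Fourier side therefore gives
\begin{equation}\label{eq:comm}
 \|[T,\chi_L]\|_{L^2\to L^2}+\|[A,\chi_L]\|_{V\to V^*}\le CL^{-1/2},\qquad L\ge1/2.
\end{equation}
Finally, on the support of $a$ we have $|\partial^\gamma\beta|\le Cr^{|\gamma|-1/2}$ for $1\le|\gamma|\le3$. So $\mu(\eta)=(\beta e^{-\i\beta H})(\alpha+\eta/r)$ is bounded on $B_1$, and its derivatives of orders one to three are $\lesssim r^{-1/2}$. Since $\Phi(x)=-2\i e^{\i\alpha\cdot x}\int\mu\psi\,e^{\i\eta\cdot x/r}\d\eta$, we obtain
\begin{equation}\label{eq:Phi}
 |\Phi(x)|\lesssim(1+|x|/r)^{-3},\qquad\text{and}\qquad
 |\Phi(x)|\lesssim r^{-1/2}+|x|/r\quad\text{if }\textstyle\int a=0.
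\end{equation}

(a) Because $d\le2$, the first bound in~\eqref{eq:Phi} gives $\|\langle x\rangle^{\eps-1}\Phi\|_{L^2}\lesssim r^\eps$. Apply~\eqref{eq:weight} and~\eqref{eq:reg}.

(b) Let $L=\ell+\operatorname{diam}Y+1$. From $A(\chi_Lu)=\chi_L\Phi+[A,\chi_L]u$ and $\|u\|_V\lesssim r^{d/2}$ we get
\[
 \ell^{-d/2}\|\chi_Lu\|_V\lesssim r^{-1/2}+\ell/r+\ell^{-1/2}(r/\ell)^{d/2}\le3r^{-1/5}.
\]
Now sum the squares of~\eqref{eq:reg}.

(c) Write $\tilde\chi=\chi_{L/2}$ and $e=u-u'$. Then $\tilde\chi e\in V$. For $v\in V$, the function $\tilde\chi v$ is a test function for both problems. Subtracting the two equations gives
\[
 \langle A(\tilde\chi e),v\rangle=\int_{\Omega_H}\nabla\tilde\chi\cdot(e\nabla\bar v-\bar v\nabla e)-\int_{\Gamma_H}\big([T,\tilde\chi]e\big)\bar v .
\]
Thus $\|\tilde\chi e\|_V\lesssim r^{d/2}L^{-1/2}$. By~\eqref{eq:weight} with $\rho=1/2$, the $H^1$ norms of $u$ and $u'$ over $\{|x|\ge L/2-\operatorname{diam}Y-2\}$ are $\lesssim r^{3/2}L^{-1/2}$. Apply~\eqref{eq:reg} to $e$ on the cells whose unit neighborhood lies in $B_{L/2}$, and to $u$ and $u'$ separately on the other cells. This bounds the first two terms. The same splitting bounds $\|e\|_{L^2(\Gamma_H)}$, which controls the third term by Plancherel's theorem.
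\end{proof}

Call $f\in C^4(\R^d)$ \emph{slowly growing} if $M_L:=h+2+\|f\|_{C^4(B_{4L})}$ is $O(L^\eps)$ for every $\eps>0$. Let $U^L$, $\phi^L$, $b^L$ belong to the profile $\chi_Lf$. For $L\le L'\le2L$, the profiles $\chi_Lf$ and $\chi_{L'}f$ agree on $B_L$. By Lemma~\ref{le:det}(c), the three quantities converge as $L\to\infty$ in the norms used there. \emph{We define $U[a]$, $\phi[a]$ and $b[a]$ for the profile $f$ as these limits.} For a beam of width $r$,
\begin{equation}\label{eq:tel}
 \tn{U[a]-U^L[a]}\le Cr^{3/2}\sum_{j\ge0}M_{2^jL}^C\,(2^jL)^{-1/2}.
\end{equation}
As $h$ is arbitrary, $u[a]$ solves the Helmholtz equation in all of $\Omega$ and vanishes on $\Gamma$. Lemma~\ref{le:det}(c) also shows that the limits do not depend on where the cutoffs are centered, and that they agree with the previous definition if $f\in C_b^4$.

\begin{lemma}\label{le:id}
Let $a,a'\in C_0^\infty(K)$.\\[1mm]
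(a) If $f$ is slowly growing, then
\begin{gather}
 \int_K\beta|b[a]|^2=\int_K\beta|a|^2,\qquad
 \int_{\R^d}|\phi[a]|^2=2(2\pi)^d\int_K\beta^2\big(|a|^2+|b[a]|^2\big),\label{eq:energy}\\
 (2\pi)^d\int_K(a+b[a])\,a'=-\int_{\R^d}\bigg[\int_Ka'(\xi)e^{-\i\xi\cdot x}\frac{\sin(\beta(\xi)f(x))}{\beta(\xi)}\d\xi\bigg]J\phi[a]\d x.\label{eq:repr}
\end{gather}
In particular, $\|\phi[a]\|_{L^2}\le C\|a\|_{L^2}$ with $C$ independent of $f$.\\[1mm]
(b) On $C_b^4(\R^d)$, the map $f\mapsto U[a]\in X_n$ is continuous. The number
\[
 \mathcal B(a,a')=2\i(2\pi)^d\int_K\beta(\xi)\,b[a](\xi)\,a'(-\xi)\d\xi
\]
is a $C^1$ function of $f\in C_b^4(\R^d)$, with derivative
\begin{equation}\label{eq:had}
 \dot f\mapsto\int_{\R^d}\dot f\,\phi[a]\,\phi[a']\d x .
\end{equation}
\end{lemma}

\begin{proof}
(a) Let first $f\in C_b^4$, so that $u\in H^2(\Omega_H)$. The vector fields $\operatorname{Im}(\bar u\nabla u)$ and $2\operatorname{Re}(\partial_z\bar u\nabla u)-(|\nabla u|^2-k^2|u|^2)e_z$ are divergence free. Their fluxes through $\Gamma$ are $0$ and $\int|\phi[a]|^2\d x$. Computing the fluxes through $\Gamma_H$ from~\eqref{eq:rc} gives~\eqref{eq:energy}; evanescent modes contribute to neither flux. Green's identity for $u$ and $v=\int a'(\xi)e^{-\i\xi\cdot x}\beta^{-1}\sin(\beta z)\d\xi$ gives~\eqref{eq:repr}. Since $|v(x,z)|\le C\langle z\rangle^3\langle x\rangle^{-3}$, all three identities pass to the limit $L\to\infty$.

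(b) This is Hadamard's formula; compare~\cite{Ki}. Pull back the problem for $f+\dot f$ by $(x,z)\mapsto(x,z+\vartheta(z)\dot f(x))$, where $\vartheta$ is smooth, equals one for $z\le M+1$, and vanishes near $H$. The transformed operator, and hence the solution, depends smoothly on small $\dot f$. Together with the local $H^4$ bounds, this gives continuity in $X_n$. The derivative $\dot u\in H^1(\Omega_H)$ of the untransformed field solves the Helmholtz equation, is upward radiating with far field $\dot b$, and equals $-\dot f\,\partial_zu=-\dot f\phi[a]/J$ on $\Gamma$. Green's identity with $v=u[a']$ yields
\[
 \dot{\mathcal B}=\int_{\Gamma_H}(v\,\partial_z\dot u-\dot u\,\partial_zv)=-\int_\Gamma\dot u\,\partial_\nu v\d S=\int\dot f\,\phi[a]\,\phi[a']\d x.\qedhere
\]
\end{proof}

\section{The Bloch Transform for Stationary Surfaces}\label{se:bloch}

Let $(\tau_n)_{n\in\Lambda}$ be a measure-preserving action on a probability space. A random field $G$ is \emph{$\alpha$-quasistationary} if
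\[
 G(x+n)=e^{\i\alpha\cdot n}\,G(x)\circ\tau_n\qquad\text{for all }n\in\Lambda,
\]
and \emph{stationary} if this holds with $\alpha=0$. Without randomness this is quasiperiodicity. We write $\av G=|Y|^{-1}\int_Y\E\,G(x)\d x$.

Call a compact set \emph{small} if no two distinct points of it differ by an element of $\Lambda^*$. Suppose that $G_\alpha$ is $\alpha$-quasistationary, is continuous in $\alpha$ with values in $L^2(\P\times Y)$, and vanishes for $\alpha$ outside a small set. Parseval's identity for Fourier series then gives the isometry property of the Bloch transform:
\begin{equation}\label{eq:pars}
 \E\int_{\R^d}\Big|\int G_\alpha\d\alpha\Big|^2\d x
 =\sum_{n\in\Lambda}\E\int_Y\Big|\int e^{\i\alpha\cdot n}G_\alpha\d\alpha\Big|^2\d x
 =(2\pi)^d\int\av{|G_\alpha|^2}\d\alpha .
\end{equation}

A random profile $f$ is \emph{admissible} if it is stationary and $\|f\|_{C^4(Y)}$ has moments of all orders. Covering $B_{4L}$ by $CL^d$ cells gives $\|M_L\|_p\le C_pL^{d/p}$. Since these norms increase with $p$,
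\begin{equation}\label{eq:ML}
 \|M_L\|_p\le C_{p,\eps}L^\eps\qquad\text{for all }p<\infty,\ \eps>0,\ L\ge1.
\end{equation}
In particular, $\sum_j2^{-2j\eps}M_{2^j}$ has finite mean, so $f$ is almost surely slowly growing.

\begin{theorem}\label{th:reg}
Let $f$ be admissible. For every $\alpha\in K$ there is an $\alpha$-quasistationary solution $w_\alpha$ of the Helmholtz equation in $\Omega$ that vanishes on $\Gamma$, such that $W_\alpha(x,t)=w_\alpha(x,f(x)+t)$ has the following properties for all $p\in[2,\infty)$.\\[1mm]
(a) The map $\alpha\mapsto W_\alpha\in L^p(\P;X_0)$ is locally H\"older continuous on $K$, and $\|W_\alpha\|_{L^p(\P;X_0)}\le C_{p,\eps}\,\beta(\alpha)^{-\eps}$ for every $\eps>0$.\\[1mm]
(b) For all $a\in C_0^\infty(K)$ we have $U[a]=\int_Ka(\alpha)W_\alpha\d\alpha$.\\[1mm]
The constants depend on $f$ only through bounds for the moments of $\|f\|_{C^4(Y)}$.
\end{theorem}

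\begin{remark}
By (b), $w_\alpha$ is the total field for the plane wave $e^{\i\alpha\cdot x-\i\beta(\alpha)z}$. The theorem takes the place of the regularity result in~\cite{LZ}. It assumes no independence or mixing, and it includes Wood anomalies.
\end{remark}

\begin{proof}
(1) Let $a$ be a beam of width $r$ and center $\alpha$, and take $L=r^4$. By~\eqref{eq:tel} and~\eqref{eq:ML}, the $L^p(\P)$ norm of $\tn{U[a]-U^L[a]}$ is at most $Cr^{\eps-1/2}$. Apply Lemma~\ref{le:det} to $\chi_Lf$ and use~\eqref{eq:ML} again. For all $p$ and $\eps$ this gives
\begin{equation}\label{eq:crude}
 \|U[a]\|_{L^p(\P;X_0)}\le C_{p,\eps}\,r^\eps .
\end{equation}
If $\int a=0$ and $\ell=r^{4/5}$, it also gives
\begin{equation}\label{eq:avg}
 \Big(\ell^{-d}\sum_{|n|\le\ell}\|U[a]\|^2_{L^2(\P;X_n)}\Big)^{1/2}\le C_\eps\, r^{\eps-1/5}.
\end{equation}

(2) We use stationarity to remove the average. Put $a_n(\alpha')=e^{\i(\alpha'-\alpha)\cdot n}a(\alpha')$. Translating the scattering problem shows that
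\begin{equation}\label{eq:shift}
 U[a](x+n,t)=e^{\i\alpha\cdot n}\,U[a_n](x,t)\circ\tau_n .
\end{equation}
For $|n|\le r$, the density $a_n-a$ is $C|n|/r$ times a beam of width $r$. For $|n|\le\ell$, \eqref{eq:crude} and~\eqref{eq:shift} therefore imply
\[
 \|U[a]\|_{L^2(\P;X_0)}\le\|U[a]\|_{L^2(\P;X_n)}+C r^{\eps-1/5}.
\]
If $\int a=0$, averaging over $n$ and using~\eqref{eq:avg} bounds the left side by $Cr^{\eps-1/5}$. Interpolate this with~\eqref{eq:crude} for the exponent $2p$, and choose $\eps$ small. We obtain $\theta=\theta(p)>0$ such that
\begin{equation}\label{eq:gain}
 \|U[a]\|_{L^p(\P;X_0)}\le C_p\,r^{-\theta}\qquad\text{for all beams of width $r$ with }\textstyle\int a=0.
\end{equation}

(3) Fix $\psi\in C_0^\infty(B_1)$ with $\int\psi=1$. Let $a_{\alpha,r}=r^d\psi(r(\cdot-\alpha))$ for $r\ge r_\alpha:=\max\{1,2/(k-|\alpha|)\}$. If $r\le r'\le2r$, then $a_{\alpha,r'}-a_{\alpha,r}$ is a bounded multiple of a beam of width $r$ with integral zero. By~\eqref{eq:gain}, the limit $W_\alpha=\lim_{r\to\infty}U[a_{\alpha,r}]$ exists, and
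\begin{equation}\label{eq:approx}
 \|W_\alpha-U[a_{\alpha,r}]\|_{L^p(\P;X_0)}\le C_p\,r^{-\theta},\qquad r\ge r_\alpha.
\end{equation}
By~\eqref{eq:shift} and~\eqref{eq:crude}, the limit exists on every cell and is $\alpha$-quasistationary. A subsequence converges almost surely in $C^1_{\rm loc}$, so the equation and the boundary condition are preserved.

Since $r_\alpha\le C\beta(\alpha)^{-2}$, the bound in (a) follows from~\eqref{eq:crude} and~\eqref{eq:approx} with $r=r_\alpha$. For $\alpha'$ close to $\alpha$, let $r=1/(2|\alpha-\alpha'|)$. Then~\eqref{eq:gain} applies to a fixed multiple of $a_{\alpha,2r}-a_{\alpha',2r}$. With~\eqref{eq:approx} this gives H\"older continuity with exponent $\theta$.

By~\eqref{eq:crude}, the map $a\mapsto U[a]$ is a distribution on $K$ with values in $L^p(\P;X_0)$. Its mollifications $U[a_{\alpha,r}]$ converge to $W_\alpha$ locally uniformly in $\alpha$. The same holds on each cell, which proves (b).
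\end{proof}

We write $\phi_\alpha=J\,\partial_tW_\alpha(\cdot,0)$ for the current of $w_\alpha$, and $\tilde\phi_\alpha=e^{-\i\alpha\cdot x}\phi_\alpha$ for its stationary factor. Both inherit Theorem~\ref{th:reg}(a), with $C(Y)$ in place of $X_0$. By~\eqref{eq:energy} and~\eqref{eq:pars}, $\int|a|^2\av{|\phi_\alpha|^2}\d\alpha\ge2\int\beta^2|a|^2\d\alpha$ for all $a$ with small support. Hence, by continuity,
\begin{equation}\label{eq:lower}
 \av{|\phi_\alpha|^2}\ge2\beta(\alpha)^2>0\qquad\text{for every }\alpha\in K.
\end{equation}

The mean far field has the same form as the far field of a perfect grating. For $j\in\Lambda^*$ and $\xi,\alpha,\alpha+j\in K$, define
\begin{equation}\label{eq:bj}
 \mu(\xi,\alpha)=\Big\langle\!\!\Big\langle e^{-\i\xi\cdot x}\,\frac{\sin(\beta(\xi)f)}{\beta(\xi)}\,J\phi_\alpha\Big\rangle\!\!\Big\rangle,
 \qquad b_j(\alpha)=-\delta_{j0}-\mu(\alpha+j,\alpha).
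\end{equation}

\begin{lemma}\label{le:mean}
Let $f$ be admissible and $a\in C_0^\infty(K)$. Then, for almost every $\xi\in K$,
\[
 \E\,b[a](\xi)=\sum_{j\in\Lambda^*}b_j(\xi-j)\,a(\xi-j).
\]
The efficiencies $e_j(\alpha)=|b_j(\alpha)|^2\beta(\alpha+j)/\beta(\alpha)$, set to zero if $\alpha+j\notin K$, are continuous on $K$.
\end{lemma}

\begin{proof}
The function $\mu$ and all its $\xi$-derivatives are continuous on $K\times K$, and $|\mu(\xi,\alpha)|\le\av{|f|J|\phi_\alpha|}$. This gives the last assertion. Take expectations in~\eqref{eq:repr} and split $\R^d$ into cells. By Theorem~\ref{th:reg}(b), the right side becomes
\[
 -|Y|\sum_{n\in\Lambda}\iint a(\alpha)a'(\xi)\mu(\xi,\alpha)e^{\i(\alpha-\xi)\cdot n}\d\xi\d\alpha .
\]
Poisson summation in $\xi$ turns this into $-(2\pi)^d\sum_j\int a(\alpha)a'(\alpha+j)\mu(\alpha+j,\alpha)\d\alpha$. As $a'$ is arbitrary, the claim follows.
\end{proof}

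\section{Fluctuations of the Far Field}\label{se:fluct}

We now specify the roughness. Let $\omega$ be real white noise on $\R^d$, with shifts $\tau_n\omega=\omega(\cdot+n)$. Let $q$ be a real, even Schwartz function, and set
\begin{equation}\label{eq:model}
 Z=q*\omega,\qquad f(x)=\Theta(x,Z(x)).
\end{equation}
Here $\Theta(x,s)$ is real, smooth and $\Lambda$-periodic in $x$, and all its derivatives of positive order are bounded. By Sobolev's embedding, $f$ is admissible. We abbreviate $\Theta'(x)=\partial_s\Theta(x,Z(x))$. The model is \emph{nondegenerate} if $\partial_s\Theta$ and $\hat q(\kappa)=\int q(x)e^{-\i\kappa\cdot x}\d x$ have no zeros. The choice $\Theta(x,s)=f_0(x)+s$ with Gaussian $q$ gives the nondegenerate model from the introduction. Nonlinear $\Theta$ give non-Gaussian heights.

We recall some facts on the Malliavin derivative $D$; see~\cite[Ch.~2]{NP}. It is a closed operator from $L^2(\P)$ to $\mathcal H=L^2(\P\times\R^d)$, obeys the chain rule, and satisfies $D_yZ(x)=q(x-y)$. Let $Q$ be the operator that multiplies the $n$th Wiener chaos by $1/(n+1)$. It is a positive, injective contraction on $L^2(\P)$ that commutes with shifts and with complex conjugation. For $F,G$ in the domain of $D$ with $\E F=0$,
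\begin{equation}\label{eq:cov}
 \E[FG]=\E\int D_yG\;QD_yF\d y .
\end{equation}
For such $F$ and $p\ge2$ we also have the Gaussian Poincar\'e inequality~\cite{Pi}
\begin{equation}\label{eq:poinc}
 \|F\|_p\le C_p\,\big\|\,\|DF\|_{L^2(\R^d)}\big\|_p .
\end{equation}

So far, the far field is only defined for almost every direction. The next lemma gives it a value in every direction, namely the mean-square limit of its averages over shrinking apertures.

\begin{lemma}\label{le:deriv}
For $a\in C_0^\infty(K)$, the function $\xi\mapsto b[a](\xi)\in L^2(\P)$ has a continuous version on $K$. For every $\xi\in K$, this version satisfies
\begin{equation}\label{eq:Db}
 Db[a](\xi)=\frac{q*(\Theta'\,\phi[a]\,\phi_{-\xi})}{2\i(2\pi)^d\beta(\xi)} .
\end{equation}
If $a$ is supported in a fixed small set $K_0\subset K$, then for all $p<\infty$
\begin{equation}\label{eq:mom}
 \|b[a](\xi)-\E\,b[a](\xi)\|_p\le C(p,K_0)\,\|a\|_{L^2}\,\beta(\xi)^{-5/4}.
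\end{equation}
\end{lemma}

\begin{proof}
By linearity we may assume that $a$ is supported in $K_0$. For the profile $\chi_Lf$, Lemma~\ref{le:id} shows that $\mathcal B(a,a')$ is a $C^1$ function of $Z\in C^4(\overline{B_{2L}})$ with bounded derivative. By the chain rule and~\eqref{eq:had}, its Malliavin derivative is $q*(\chi_L\Theta'\phi^L[a]\phi^L[a'])$.

As $L\to\infty$, the currents converge almost surely in $L^2(\R^d)$. Their norms and the numbers $\mathcal B(a,a')$ obey deterministic bounds by~\eqref{eq:energy}. Convolution with $q$ maps $L^1$ to $L^2$. Dominated convergence and the closedness of $D$ thus give, for the profile $f$,
\begin{equation}\label{eq:DB}
 D\mathcal B(a,a')=q*(\Theta'\phi[a]\phi[a']).
\end{equation}

For a stationary field $G$, apply~\eqref{eq:pars} to $a(\alpha)\phi_\alpha G$. Theorem~\ref{th:reg} with $p=4$ gives
\begin{equation}\label{eq:prod}
 \|\phi[a]\,G\|_{\mathcal H}\le C(K_0)\,\|a\|_{L^2}\sup_x\|G(x)\|_4 .
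\end{equation}
Hence $\phi[a]\tilde\phi_{-\xi}\in\mathcal H$ depends continuously on $\xi$. Multiplication by $e^{-\i\xi\cdot x}$ is strongly continuous on $\mathcal H$, so $P(\xi):=q*(\Theta'\phi[a]\phi_{-\xi})\in\mathcal H$ is continuous too. Equation~\eqref{eq:DB} now reads $D\mathcal B(a,a')=\int a'(-\xi)P(\xi)\d\xi$.

By~\eqref{eq:poinc}, the restriction of $D$ to centered variables has closed range and a bounded inverse. Letting $a'$ run through an approximate identity shows that $P(\xi)$ lies in this range. Then $D^{-1}P(\xi)$ is continuous in $\xi$, and it equals $2\i(2\pi)^d\beta\,(b[a]-\E\,b[a])$ almost everywhere. The mean is continuous by Lemma~\ref{le:mean}. This proves~\eqref{eq:Db}.

For $p\ge2$, the inequalities of Young and H\"older give
\[
 \|P(\xi)\|_{L^2(\R^d)}^p\le C\,\|\phi[a]\|_{L^2}^{p-2}\int|\phi[a]|^2|\phi_{-\xi}|^p\d x .
\]
By Lemma~\ref{le:id}(a) and~\eqref{eq:prod} with $G=|\phi_{-\xi}|^{p/2}$, the expectation is at most $C\|a\|_{L^2}^p\beta(\xi)^{-p/4}$. Now~\eqref{eq:mom} follows from~\eqref{eq:poinc}.
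\end{proof}

The form of the derivative alone implies asymptotic normality.

\begin{lemma}\label{le:clt}
For $i=1,\dots,m$, let $g_i\in L^2(\R^d)$ and let $\Psi_i$ be $\kappa_i$-quasistationary with $\sup_y\|\Psi_i(y)\|_2<\infty$. Let $F_R^i$ be centered complex random variables such that
\[
 D_yF^i_R=R^{-d/2}g_i(y/R)\,\Psi_i(y)+o(1)\quad\text{in $\mathcal H$ as }R\to\infty.
\]
Then $(F_R^1,\dots,F_R^m)$ converges in distribution, and with second moments, to a centered Gaussian vector $(F^1,\dots,F^m)$ in $\mathbb C^m=\R^{2m}$ with
\[
 \E\,F^i\overline{F^j}=\mathbf 1_{\Lambda^*}(\kappa_i-\kappa_j)\,\av{\Psi_i\,Q\overline{\Psi_j}}\int g_i\overline{g_j},\qquad
 \E\,F^iF^j=\mathbf 1_{\Lambda^*}(\kappa_i+\kappa_j)\,\av{\Psi_i\,Q\Psi_j}\int g_ig_j .
\]
\end{lemma}

\begin{proof}
Let $G$ be $\kappa$-quasistationary with $\sup_y\|G(y)\|_1<\infty$, and let $g\in L^1(\R^d)$. We claim that
\begin{equation}\label{eq:erg}
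 R^{-d}\int g(y/R)\,G(y)\d y\to\mathbf 1_{\Lambda^*}(\kappa)\,\av G\int g\qquad\text{in }L^1(\P).
\end{equation}
By density it suffices to treat the indicator of a parallelepiped with edges parallel to those of $Y$. In that case~\eqref{eq:erg} is the mean ergodic theorem for the isometries $F\mapsto e^{\i\kappa\cdot n}F\circ\tau_n$, applied to $\int_YG$. Indeed, shifts of white noise are mixing. The fixed vectors are therefore the constants if $\kappa\in\Lambda^*$, and zero otherwise.

Apply~\eqref{eq:erg} to $\Psi_iQ\overline{\Psi_j}$ and $\Psi_iQ\Psi_j$. It shows that $\int D_yF_R^i\,QD_y\overline{F_R^j}\d y$ and $\int D_yF_R^i\,QD_yF_R^j\d y$ converge in $L^1(\P)$ to the stated constants. By~\eqref{eq:cov}, the second moments converge.

Let $F_R$ be a real linear combination of the real and imaginary parts of the $F_R^i$. Then $v_R=\int D_yF_R\,QD_yF_R\d y$ converges in $L^1(\P)$ to the constant $v=\lim\E F_R^2$. For $c_R(t)=\E e^{\i tF_R}$, identity~\eqref{eq:cov} gives
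\[
 c_R'(t)=-t\,\E[v_Re^{\i tF_R}]=-tv\,c_R(t)+o(1),
\]
locally uniformly in $t$. Hence $c_R(t)\to e^{-vt^2/2}$.
\end{proof}

\section{The Scattering Coefficient and Rayleigh's Law}\label{se:main}

Fix an incident direction $\alpha\in K$ and a Schwartz function $\psi$ with $\|\psi\|_{L^2}=1$. Let $\zeta\in C_0^\infty(K)$ have small support and equal one near $\alpha$. We set
\[
 a_R=R^{d/2}\,\zeta\,\psi(R(\cdot-\alpha)),\qquad
 S_R(\xi)=\big(\beta(\xi)/\beta(\alpha)\big)^{1/2}\,b[a_R](\xi).
\]
For Gaussian $\psi$, the incident field is a Gaussian beam with waist proportional to $R$. By~\eqref{eq:energy}, the integral $\int_K|S_R|^2$ is deterministic and tends to one. So $|S_R|^2$ is the density of the reflected fraction of power. Define the \emph{scattering coefficient} by
\begin{equation}\label{eq:sigma}
 \sigma(\xi,\alpha)=\frac{\av{\Psi_{\xi,\alpha}\,Q\overline{\Psi_{\xi,\alpha}}}}{4(2\pi)^d\,\beta(\xi)\beta(\alpha)},
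 \qquad\Psi_{\xi,\alpha}=q*(\Theta'\,\phi_\alpha\,\phi_{-\xi}).
\end{equation}

\begin{theorem}\label{th:main}
Let $d\in\{1,2\}$ and $k>0$, let $f$ be given by~\eqref{eq:model}, and let $R\to\infty$.\\[1mm]
(a) The function $\sigma$ is finite and continuous on $K\times K$, and $\sigma(\xi,\alpha)=\sigma(-\alpha,-\xi)$. For every $\xi\in K$ we have $\Var S_R(\xi)\to\sigma(\xi,\alpha)$. If the model is nondegenerate, then $\sigma>0$ everywhere.\\[1mm]
(b) Let $\xi\in K$ with $2(\xi-\alpha)\notin\Lambda^*$. The process $\eta\mapsto S_R(\xi+\eta/R)$ converges, in finite-dimensional distributions and with all moments, to the centered complex Gaussian process $S$ with
\[
 \E\,S(\eta)\overline{S(\eta')}=\sigma(\xi,\alpha)\int\psi(t+\eta)\overline{\psi(t+\eta')}\d t,\qquad\E\,S(\eta)S(\eta')=0.
\]
In particular, $\E|S_R(\xi)|^{2m}\to m!\,\sigma(\xi,\alpha)^m$. In the nondegenerate case,
\[
 \P\big(|S_R(\xi)|^2>t\,\sigma(\xi,\alpha)\big)\to e^{-t}\qquad\text{for all }t\ge0.
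\]
(c) For every $g\in C(\overline K)$,
\[
 \int_Kg\,|S_R|^2\d\xi\to\sum_{j\in\Lambda^*:\,\alpha+j\in K}e_j(\alpha)\,g(\alpha+j)+\int_Kg(\xi)\,\sigma(\xi,\alpha)\d\xi\qquad\text{in }L^1(\P).
\]
In particular, $\sum_je_j(\alpha)+\int_K\sigma(\xi,\alpha)\d\xi=1$.
\end{theorem}

\begin{remark}
(a) If $\Theta$ does not depend on $x$, the lattice can be taken arbitrarily fine. Then only the specular order remains, and (b) holds for every $\xi\ne\alpha$.\\[1mm]
(b) The proof also gives the joint limit for several pairs of directions. The centered amplitudes for $(\xi,\alpha)$ and $(\xi',\alpha')$ become independent unless $(\xi-\alpha)\pm(\xi'-\alpha')\in\Lambda^*$ for one of the signs. The minus sign corresponds to the angular memory effect of optics.\\[1mm]
(c) We do not prove convergence rates. The sound-soft condition enters through Theorem~\ref{th:known}(a), whose analogue fails for structures that carry guided waves.
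\end{remark}

\begin{proof}
(1) \emph{The derivative for wide beams.} Fix $\xi\in K$ and $\eta\in\R^d$, and let $\xi_R=\xi+\eta/R$. In this step, $o(1)$ refers to the norm of $\mathcal H$. By~\eqref{eq:prod} and Theorem~\ref{th:reg}(a),
\[
 \phi[a_R]\,(\tilde\phi_{-\xi_R}-\tilde\phi_{-\xi})=o(1).
\]
Let $\gamma_R(x)=\int a_R(\alpha')e^{\i(\alpha'-\alpha)\cdot x}\d\alpha'$. Identity~\eqref{eq:pars} gives
\[
 \big\|(\phi[a_R]-\gamma_R\phi_\alpha)\,\tilde\phi_{-\xi}\big\|^2_{\mathcal H}
 =(2\pi)^d\int|a_R(\alpha')|^2\,\av{|\tilde\phi_{\alpha'}-\tilde\phi_\alpha|^2\,|\tilde\phi_{-\xi}|^2}\d\alpha'.
\]
This tends to zero, because $|a_R|^2$ concentrates at $\alpha$ and $\tilde\phi_{\alpha'}$ is continuous in $L^4$. Put $g_\eta(x)=\int\psi(t+\eta)e^{\i t\cdot x}\d t$. By Plancherel's theorem, $e^{-\i\eta\cdot x/R}\gamma_R(x)-R^{-d/2}g_\eta(x/R)\to0$ in $L^2(\R^d)$. Altogether,
\[
 \phi[a_R]\,\phi_{-\xi_R}=R^{-d/2}g_\eta(\cdot/R)\,\phi_\alpha\phi_{-\xi}+o(1).
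\]
Insert this into~\eqref{eq:Db} and move the factor $R^{-d/2}g_\eta(\cdot/R)$ out of the convolution. The error is at most
\[
 C\sup_x\|\phi_\alpha(x)\phi_{-\xi}(x)\|_2\int|q(t)|\,\|g_\eta(\cdot+t/R)-g_\eta\|_{L^2}\d t\to0 .
\]
We conclude that
\begin{equation}\label{eq:DS}
 D_yS_R(\xi_R)=\frac{R^{-d/2}g_\eta(y/R)\,\Psi_{\xi,\alpha}(y)}{2\i(2\pi)^d\sqrt{\beta(\xi)\beta(\alpha)}}+o(1).
\end{equation}

(2) \emph{The Gaussian limit.} The field $\Psi_{\xi,\alpha}$ is $(\alpha-\xi)$-quasistationary, and $\Psi_{\xi,\alpha}=\Psi_{-\alpha,-\xi}$. By Theorem~\ref{th:reg}, $\sup_y\|\Psi_{\xi,\alpha}(y)\|_2$ is finite and $\Psi_{\xi,\alpha}\in L^2(\P\times Y)$ is continuous in $(\xi,\alpha)$. So $\sigma$ is finite, continuous and reciprocal.

Write $S_R^\circ=S_R-\E S_R$. By~\eqref{eq:DS}, Lemma~\ref{le:clt} applies to any finite collection of variables $S_R^\circ(\xi+\eta/R)$. Since $\int g_\eta\overline{g_{\eta'}}=(2\pi)^d\int\psi(t+\eta)\overline{\psi(t+\eta')}\d t$, it gives the variance in (a) and the covariances in (b). By~\eqref{eq:mom},
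\begin{equation}\label{eq:dom}
 \|S_R^\circ(\xi)\|_p\le C_p\,\beta(\xi)^{-3/4}\qquad\text{for all }R\ge1,\ \xi\in K,
\end{equation}
so all moments converge. Under the assumption of (b) we have $\xi-\alpha\notin\Lambda^*$. Lemma~\ref{le:mean} and the decay of $\psi$ then give $\E S_R(\xi_R)\to0$. The squared modulus of a circular Gaussian variable is exponentially distributed. Thus (a) and (b) follow once positivity is shown.

(3) \emph{Positivity.} Let the model be nondegenerate and suppose that $\sigma(\xi,\alpha)=0$. As $Q$ is positive and injective, $\Psi_{\xi,\alpha}$ vanishes almost surely on $Y$, and hence on $\R^d$. The function $G=\Theta'\phi_\alpha\phi_{-\xi}$ is almost surely continuous. It is almost surely a tempered distribution, since $\E\int\langle x\rangle^{-3}|G|\d x<\infty$. From $\hat q\,\hat G=0$ we get $G=0$, and therefore $\phi_\alpha\phi_{-\xi}\equiv0$.

If $\phi_\alpha\not\equiv0$, then $\phi_{-\xi}$ vanishes on an open set. So $w_{-\xi}$ has zero Cauchy data on a piece of $\Gamma$, and it vanishes identically by unique continuation. Hence almost surely one of the events $\{\phi_\alpha\equiv0\}$ and $\{\phi_{-\xi}\equiv0\}$ occurs. Both are shift invariant, so by ergodicity one of them has probability one. This contradicts~\eqref{eq:lower}.

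(4) \emph{The reflected power.} We may take $g$ real. Expand
\[
 |S_R|^2=|\E S_R|^2+2\operatorname{Re}\big(S_R^\circ\,\overline{\E S_R}\big)+|S_R^\circ|^2 .
\]
The terms of the sum in Lemma~\ref{le:mean} have disjoint supports, since $\zeta$ has small support. Therefore
\[
 \int_Kg\,|\E S_R|^2=\sum_j\int g(\alpha'+j)\,e_j(\alpha')\,\frac{\beta(\alpha')}{\beta(\alpha)}\,|a_R(\alpha')|^2\d\alpha'\to\sum_je_j(\alpha)\,g(\alpha+j).
\]
The functions $|\E S_R|$ are bounded in $L^2(K)$ and tend to zero almost everywhere, hence weakly. Since $\beta^{-3/4}\in L^2(K)$, estimate~\eqref{eq:dom} shows that the mixed term tends to zero in $L^1(\P\times K)$.

By (a), \eqref{eq:dom} and dominated convergence, $\E\int g|S_R^\circ|^2\to\int g\,\sigma(\cdot,\alpha)$. Finally,
\[
 \Var\int_Kg\,|S_R^\circ|^2=\iint g(\xi)g(\xi')\operatorname{Cov}\big(|S_R^\circ(\xi)|^2,|S_R^\circ(\xi')|^2\big)\d\xi\d\xi'.
\]
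For almost every $(\xi,\xi')$, neither $\xi-\xi'$ nor $\xi+\xi'-2\alpha$ lies in $\Lambda^*$. The two amplitudes then have independent limits by Lemma~\ref{le:clt}, and the covariance tends to zero. It is dominated by $C\beta(\xi)^{-3/2}\beta(\xi')^{-3/2}$, which is integrable. So the variance tends to zero, and the limit in (c) follows. The energy balance is the case $g=1$.
\end{proof}

\section{Convergence of the Supercell Scheme}\label{se:cell}

In computations, a sample of the rough surface is often repeated periodically; see~\cite{Ra}. We show that the efficiencies of the resulting grating recover $\sigma$ and the $e_j$. The first step is a stability result.

\begin{lemma}\label{le:stab}
Let $f$ and $f_N$ be admissible profiles on one probability space, possibly for different actions of $\Lambda$. Suppose that each moment of $\|f_N\|_{C^4(Y)}$ is bounded in $N$, and that $f_N\to f$ in $C^4_{\rm loc}$ in probability. Then the currents satisfy $\phi^N_\alpha\to\phi_\alpha$ in $L^p(\P;C(n+Y))$ for all $p<\infty$ and $n\in\Lambda$, locally uniformly in $\alpha\in K$.
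\end{lemma}

\begin{proof}
After a translation we may take $n=0$. The H\"older bound in Theorem~\ref{th:reg} is uniform in $N$, so it suffices to treat a fixed $\alpha$. By~\eqref{eq:approx}, \eqref{eq:tel} and~\eqref{eq:ML}, we can choose $r$ and then $L$ so that $U^L[a_{\alpha,r}]$ is as close to $W_\alpha$ as we like, for all the profiles at once. For fixed $r$ and $L$, Lemma~\ref{le:id}(b) gives convergence in probability as $N\to\infty$. The uniform bounds for higher moments turn this into convergence in $L^p$. The factors $J$ converge in every $L^p$ as well.
\end{proof}

For $N\in\mathbb N$, let $\omega_N$ be the $N\Lambda$-periodic extension of the white noise on $NY$, and let $f_N(x)=\Theta(x,(q*\omega_N)(x))$. For this smooth periodic graph, the quasiperiodic problem with an incident plane wave is uniquely solvable. Its solution depends continuously on $\alpha$, and integrating it against $a$ gives $u[a]$; see~\cite{LN,L,LZ}. By~\eqref{eq:approx}, it is therefore the field $w_\alpha^N$ of Theorem~\ref{th:reg}. Above the surface,
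\[
 w^N_\alpha(x,z)=e^{\i\alpha\cdot x-\i\beta(\alpha)z}+\sum_{\xi\in\alpha+N^{-1}\Lambda^*}b^N(\xi)\,e^{\i\xi\cdot x+\i\beta(\xi)z}.
\]
The efficiency of a propagating order is $e^N(\xi)=|b^N(\xi)|^2\beta(\xi)/\beta(\alpha)$.

\begin{theorem}\label{th:cell}
Let $\alpha\in K$ and $N\to\infty$. For $j\in\Lambda^*$ with $\alpha+j\in K$, we have $e^N(\alpha+j)\to e_j(\alpha)$ in $L^1(\P)$. If $\xi_N-\alpha\in N^{-1}\Lambda^*\setminus\Lambda^*$ and $\xi_N\to\xi\in K$, then
\[
 \frac{N^d|Y|}{(2\pi)^d}\;\E\,e^N(\xi_N)\to\sigma(\xi,\alpha).
\]
\end{theorem}

\begin{proof}
The profile $f_N$ is stationary for the cyclic shifts of the noise on $NY$, and these shifts commute with $Q$. Since $q$ is a Schwartz function, each derivative of $q*\omega_N$ has variance bounded in $N$. It converges to the corresponding derivative of $Z$ in $L^2(\P)$, locally uniformly in $x$. By Sobolev's embedding, Lemma~\ref{le:stab} applies.

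The computations of Lemma~\ref{le:id}, carried out on one period, give for every propagating order $\xi$
\begin{align*}
 \delta_{\xi\alpha}+b^N(\xi)&=-\frac1{N^d|Y|}\int_{NY}e^{-\i\xi\cdot x}\,\frac{\sin(\beta(\xi)f_N)}{\beta(\xi)}\,J_N\,\phi^N_\alpha\d x,\\
 2\i\beta(\xi)\,\dot b^N(\xi)&=\frac1{N^d|Y|}\int_{NY}\dot f\,\phi^N_\alpha\,\phi^N_{-\xi}\d x .
\end{align*}
In the first formula, the mean of the integrand is $(\alpha-\xi)$-quasiperiodic. Hence $\E\,b^N(\xi)=0$ if $\xi-\alpha\notin\Lambda^*$. By~\eqref{eq:bj} and Lemma~\ref{le:stab}, we also have $\E\,b^N(\alpha+j)\to b_j(\alpha)$.

Let $\Psi^N_{\xi,\alpha}$ be defined as in~\eqref{eq:sigma} for the profile $f_N$. The second formula gives $D_yb^N(\xi)=\Psi^N_{\xi,\alpha}(y)/(2\i\beta(\xi)N^d|Y|)$ for $y\in NY$, and zero elsewhere. By~\eqref{eq:cov} and stationarity,
\[
 \Var b^N(\xi)=\frac{\av{\Psi^N_{\xi,\alpha}\,Q\overline{\Psi^N_{\xi,\alpha}}}}{4\beta(\xi)^2\,N^d|Y|}.
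\]
The fourth moments of the currents are bounded uniformly in $N$ and $x$, locally uniformly in the direction. So the variance is $O(N^{-d})$, which proves the first claim. By Lemma~\ref{le:stab} and dominated convergence in the convolution, $\Psi^N_{\xi_N,\alpha}\to\Psi_{\xi,\alpha}$ in $L^2(\P\times Y)$. This proves the second claim.
\end{proof}

\section{An Example}\label{se:ex}

We finish by comparing~\eqref{eq:sigma} with classical perturbation theory. Let $f=f_0+\delta Z$ and $\delta\to0$. By Lemma~\ref{le:stab}, the currents converge to the quasiperiodic currents $\phi^0_\alpha$ of the perfect grating $f_0$. Since $\Theta'=\delta$ and $Q$ fixes deterministic quantities,
\[
 \lim_{\delta\to0}\frac{\sigma(\xi,\alpha)}{\delta^2}
 =\frac1{4(2\pi)^d\beta(\xi)\beta(\alpha)|Y|}\int_Y\big|q*(\phi^0_\alpha\,\phi^0_{-\xi})\big|^2\d y .
\]
To leading order, the stray light of a slightly rough grating is thus determined by two cell problems of the kind solved in~\cite{LZ}. For $f_0=0$ we have $\phi^0_\alpha=-2\i\beta(\alpha)e^{\i\alpha\cdot x}$, and therefore
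\[
 \sigma(\xi,\alpha)=4\,\beta(\xi)\beta(\alpha)\,\frac{\delta^2|\hat q(\xi-\alpha)|^2}{(2\pi)^d}+o(\delta^2).
\]
The fraction is the power spectrum of the surface. This is the sound-soft form of Rice's formula~\cite{Rice,Vo}, here obtained as the limit of the exact scattering coefficient.

\begin{thebibliography}{99}

\bibitem{BN} G.~Bal and A.~Nair, Complex Gaussianity of long-distance random wave processes, preprint, 2024.

\bibitem{BS} P.~Beckmann and A.~Spizzichino, \emph{The Scattering of Electromagnetic Waves from Rough Surfaces}, Pergamon, 1963.

\bibitem{CE} S.~N.~Chandler-Wilde and J.~Elschner, Variational approach in weighted Sobolev spaces to scattering by unbounded rough surfaces, \emph{SIAM J. Math. Anal.} 42 (2010), 2554--2580.

\bibitem{CM} S.~N.~Chandler-Wilde and P.~Monk, Existence, uniqueness, and variational methods for scattering by unbounded rough surfaces, \emph{SIAM J. Math. Anal.} 37 (2005), 598--618.

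\bibitem{GS} J.~Garnier and K.~S{\o}lna, Fourth-moment analysis for wave propagation in the white-noise paraxial regime, \emph{Arch. Ration. Mech. Anal.} 220 (2016), 37--81.

\bibitem{Go} J.~W.~Goodman, Some fundamental properties of speckle, \emph{J. Opt. Soc. Am.} 66 (1976), 1145--1150.

\bibitem{GM} Y.~Gu and J.-C.~Mourrat, Scaling limit of fluctuations in stochastic homogenization, \emph{Multiscale Model. Simul.} 14 (2016), 452--481.

\bibitem{Ki} A.~Kirsch, The domain derivative and two applications in inverse scattering theory, \emph{Inverse Problems} 9 (1993), 81--96.

\bibitem{L} A.~Lechleiter, The Floquet-Bloch transform and scattering from locally perturbed periodic surfaces, \emph{J. Math. Anal. Appl.} 446 (2017), 605--627.

\bibitem{LN} A.~Lechleiter and D.-L.~Nguyen, Scattering of Herglotz waves from periodic structures and mapping properties of the Bloch transform, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 145 (2015), 1283--1311.

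\bibitem{LZ} A.~Lechleiter and R.~Zhang, A convergent numerical scheme for scattering of aperiodic waves from periodic surfaces based on the Floquet-Bloch transform, \emph{SIAM J. Numer. Anal.} 55 (2017), 713--736.

\bibitem{MO} J.-C.~Mourrat and F.~Otto, Correlation structure of the corrector in stochastic homogenization, \emph{Ann. Probab.} 44 (2016), 3207--3233.

\bibitem{NOM} J.~Nakayama, H.~Ogura and B.~Matsumoto, A probabilistic theory of scattering from a random rough surface, \emph{Radio Sci.} 15 (1980), 1049--1057.

\bibitem{NP} I.~Nourdin and G.~Peccati, \emph{Normal Approximations with Malliavin Calculus}, Cambridge University Press, 2012.

\bibitem{NO} D.~Nualart and S.~Ortiz-Latorre, Central limit theorems for multiple stochastic integrals and Malliavin calculus, \emph{Stochastic Process. Appl.} 118 (2008), 614--628.

\bibitem{Pi} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, in \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

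\bibitem{Ra} A.~Rathsfeld, Simulating rough surfaces by periodic and biperiodic gratings, WIAS Preprint 2989, Berlin.

\bibitem{Rice} S.~O.~Rice, Reflection of electromagnetic waves from slightly rough surfaces, \emph{Comm. Pure Appl. Math.} 4 (1951), 351--378.

\bibitem{Vo} A.~G.~Voronovich, \emph{Wave Scattering from Rough Surfaces}, Springer, 1994.

\bibitem{Z} R.~Zhang, A high order numerical method for scattering from locally perturbed periodic surfaces, \emph{SIAM J. Sci. Comput.} 40 (2018), A2286--A2314.

\end{thebibliography}

\end{document}
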